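# Exact singularities, completeness and uniqueness of the Kähler–Ricci flow from a positive current

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximal twisted Kähler–Ricci flow starting from a closed positive current that may have positive Lelong numbers. For any twisting form, we determine all divisorial Lelong numbers of the flow and the exact region of space-time where it is smooth. For the Kähler–Ricci flow itself, and for any semipositive twist, we prove that the metric is complete on its regular locus at every positive time. In that case the flow is also the only complete weak solution, and it depends continuously on the initial current. The main tool is a Harnack inequality that needs no Ricci curvature bound.

## 1. Introduction

### 1.1 Setting

Let $(X,\omega)$ be a connected compact Kähler manifold of dimension $n$. Fix a smooth closed real $(1,1)$-form $\eta$ and a smooth volume form $\mu$. Put $dd^c=i\partial\bar\partial$, $\chi=\eta-\operatorname{Ric}(\mu)$ and $\theta_t=\omega+t\chi$. For $\omega_t=\theta_t+dd^c\varphi_t$, the flow $\partial_t\omega_t=-\operatorname{Ric}(\omega_t)+\eta$ becomes

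$$(\theta_t+dd^c\varphi_t)^n=e^{\dot\varphi_t}\mu. \tag{1.1}$$

Smooth solutions exist up to $T_{\max}=\sup\{t:\{\theta_t\}\text{ is Kähler}\}$ [TZ].

For a quasi-psh function $u$, let $\nu(u,x)$ be its Lelong number. Its Arnold multiplicities are

$$\lambda(u,x)=\inf\{t>0: e^{-u/t}\text{ is integrable near }x\},\qquad \lambda(u)=\sup_x\lambda(u,x).$$

Throughout, $\varphi_0\in \mathrm{PSH}(X,\omega)$ satisfies the hypothesis of Di Nezza–Lu [DL]:

$$\lambda_0:=\lambda(\varphi_0)<T_{\max}.$$

Take smooth strictly $\omega$-psh functions $\varphi_0^j\downarrow\varphi_0$. The corresponding smooth solutions $\varphi^j_t$ decrease to the *maximal flow* $\varphi_t\in\mathrm{PSH}(X,\theta_t)$. It is independent of the approximation, is monotone in $\varphi_0$, commutes with adding constants, and tends to $\varphi_0$ in $L^1$ as $t\to0$ [GZ2, DL].

### 1.2 Previous results

Guedj–Zeriahi [GZ2] proved that $\varphi_t$ is smooth for $t>\lambda_0$. Di Nezza–Lu [DL] proved that for $t>\varepsilon$ it is smooth outside some Lelong superlevel set of $\varphi_0$; see [Da] for a Hermitian version. They also proved uniqueness and stability when $\lambda_0=0$. For $\lambda_0>0$ they proved uniqueness among solutions that differ from the maximal one by a bounded function. The comparison principle of [DGL1] allows an error of full Monge–Ampère mass instead.

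Di Nezza–Guedj–Lu [DGL2] consider the twist $\eta=\operatorname{Ric}(\mu)$ and prove

$$(\lambda(\varphi_0,x)-t)_+\le\lambda(\varphi_t,x)\le(1-t/\lambda_0)_+\,\lambda(\varphi_0,x).$$

They conjecture that the first inequality is an equality. They also conjecture that, between jumping times, $\omega_t$ is a Kähler current and is complete on $\{\lambda(\varphi_0,\cdot)<t\}$. Completeness is proved in [DGL1, DGL2] in the following cases:

- dimension one;
- certain log smooth divisorial data;
- analytic singularities satisfying a positivity condition, for short time;
- isolated homogeneous singularities.

Qin [Q] disproved the equality in every dimension $n\ge2$. He computed the singularities for short time when the initial current is a simple normal crossing divisor and the positive part of its reduced class is semipositive.

Uniqueness of instantaneously complete flows is due to Topping [To] for $n=1$. Huang–Peng [HP] prove it in higher dimension for smooth initial metrics on a fixed manifold, controlled by a complete reference metric.

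### 1.3 New results

Let $E$ be a prime divisor on a smooth modification $\pi:Y\to X$. Let $A_E=1+\operatorname{ord}_EK_{Y/X}$. Let $\nu_E(u)$ be the generic Lelong number of $u\circ\pi$ along $E$, normalized by $\nu_E(\log|f|^2)=\operatorname{ord}_Ef$. For $0\le t<T_{\max}$ define

$$\mathcal A_t=\{u\in\mathrm{PSH}(X,\theta_t):\ \nu_E(u)\ge\nu_E(\varphi_0)-tA_E\ \text{ for all }E\},$$

$$\tau(x)=\inf\{t:\ \nu(u,x)=0\text{ for some }u\in\mathcal A_t\},\qquad Z_t=\{\tau\ge t\}.$$

These definitions do not involve the flow. The function $\tau$ depends only on the classes $\{\omega\},\{\eta\}$ and the numbers $\nu_E(\varphi_0)$.

**Theorem A (exact singularities).** *Let $\eta$ be arbitrary and $0<t<T_{\max}$.*

1. *For every $E$, we have $\nu_E(\varphi_t)=\min_{u\in\mathcal A_t}\nu_E(u)$.*
2. *The set $\mathcal R=\{(t,x):\tau(x)<t<T_{\max}\}$ is open. On it, $\varphi^j\to\varphi$ in $C^\infty_{\rm loc}$ and $\omega_t$ is Kähler. If $t<\tau(x)$, then $\nu(\varphi_t,x)>0$. Thus $\mathcal R$ is exactly the set of points near which $\varphi$ is smooth, and also the set of points near which it is bounded.*
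3. *$Z_t$ is a proper analytic subset of $X$, and $Z_s=Z_t$ for all $s<t$ close to $t$.*

**Theorem B (completeness).** *Let $0<t<T_{\max}$, and assume one of the following.*

- *(i) $\eta\ge0$ near every positive-dimensional component of $Z_t$. This always holds for the Kähler–Ricci flow $\eta=0$.*
- *(ii) $\omega+dd^c\varphi_0\ge\varepsilon\omega$ with $0<\varepsilon<1$, and $t<c_0\varepsilon$, where $c_0=c_0(X,\omega,\eta)>0$.*

*Then $\omega_t$ is a complete Kähler metric on $X\setminus Z_t$, and $Z_t=\{\varphi_t=-\infty\}$. For fixed $y\notin Z_t$ there are $c,C>0$ such that, for $x\notin Z_t$ near $Z_t$,*

$$d_{\omega_t}(x,y)\ \ge\ c\log\log\frac1{\operatorname{dist}_\omega(x,Z_t)}-C. \tag{1.2}$$

The rate in (1.2) is that of a Poincaré cusp, so it is optimal. The times at which $Z_t$ jumps are included.

**Corollary C.** *Let $\eta$ be arbitrary, and suppose that $\{\nu(\varphi_0,\cdot)>0\}$ is at most countable. Then, for $0<t<T_{\max}$,*

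$$\lambda(\varphi_t,x)=(\lambda(\varphi_0,x)-t)_+,\qquad Z_t=\{\lambda(\varphi_0,\cdot)\ge t\},$$

*and $\omega_t$ is a Kähler current that is complete on $X\setminus Z_t$. In particular, the whole conjecture of [DGL2] holds for arbitrary isolated singularities.*

A *weak flow* is an $L^1$-continuous family $\psi_t\in\mathrm{PSH}(X,\theta_t)$, $0\le t<T_{\max}$, together with an open set $\mathcal U\subset(0,T_{\max})\times X$ on which $\psi$ is a smooth solution of (1.1). We require the time slices $\Omega_t$ of $\mathcal U$ to be nonempty Zariski open sets that increase with $t$ and equal $X$ for some $t$. This includes the weak solutions of [DL]. The flow is *complete* if $(\Omega_t,\theta_t+dd^c\psi_t)$ is complete for every $t>0$.

**Theorem D (uniqueness and stability).** *Assume $\eta\ge0$.*

1. *The maximal flow is the unique complete weak flow starting from $\varphi_0$.*
2. *Let $u_k\in\mathrm{PSH}(X,\omega)$ tend to $\varphi_0$ in $L^1$. Then the maximal flows from $u_k$ converge to $\varphi$ in $L^1(X)$ at each time, and in $C^\infty_{\rm loc}(\mathcal R)$.*

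Theorem A is the sharp form of Theorem A of [DL]. For $\eta\geq 0$, Theorem D extends Theorem B of [DL] to positive Lelong numbers. For a general twist, completeness outside cases (i) and (ii) is not settled here. We also do not recover the finer metric asymptotics that [DGL1, DGL2] obtain in their special cases.

## 2. Tools

Replacing $\mu$ by $e^\beta\mu$ replaces $\varphi_t$ by $\varphi_t-t\beta$ and leaves $\omega_t$ unchanged. So we fix an arbitrary $T\in(\lambda_0,T_{\max})$ and assume that $\theta_t$ is Kähler for $0\le t\le T$. Put $V=\max_{t\le T}\int_X\theta_t^n$.

### 2.1 Singularities

A quasi-psh function has *analytic singularities* if it is locally $c\log\sum|f_i|^2+O(1)$ and is smooth away from its poles. We quote three theorems.

**Demailly's approximation** ([De]; see [DL, §2.4]). If $u\in\mathrm{PSH}(X,\theta)$, there are $u_m\ge u$ with analytic singularities such that $\theta+dd^cu_m\ge-\varepsilon_m\omega$, $\varepsilon_m\to0$, and $e^{m(u_m-u)}\in L^1$.

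**The valuative criterion** [BFJ, Theorem 5.5]. Let $u$ be psh and $f$ holomorphic near $x$. Suppose that for some $\varepsilon>0$ we have $\nu_E(u)\le(1-\varepsilon)(\operatorname{ord}_Ef+A_E)$ for all $E$ with $\pi(E)=\{x\}$. Then $|f|^2e^{-u}$ is integrable near $x$.

**Semicontinuity** [DK]. If $u_k\to u$ in $\mathrm{PSH}(X,\omega)$ and $t>\lambda(u)$, then $e^{-u_k/t}\to e^{-u/t}$ in $L^1$.

**Lemma 2.1.** *Let $u,v$ be quasi-psh.*

*(a) If $e^{v-u}$ is integrable on an open set meeting $\pi(E)$, then $\nu_E(u)\le\nu_E(v)+A_E$.*

*(b) If $v$ has analytic singularities and $\nu_E(u)\le\nu_E(v)+(1-\varepsilon)A_E$ for all $E$, then $e^{v-u}\in L^p(X)$ for some $p>1$.*

*Proof.* (a) Work near a very general point of $E=\{z_1=0\}$. By Siu's theorem, $v\circ\pi=\nu_E(v)\log|z_1|^2+v'$, where $v'$ has zero Lelong number at that point. Also $u\circ\pi\le\nu_E(u)\log|z_1|^2+C$. Hence $|z_1|^{2\alpha}e^{v'}$ is integrable, where $\alpha=\nu_E(v)-\nu_E(u)+A_E-1$.

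By Skoda's theorem, each power of $e^{-v'}$ is integrable near the point. Hölder's inequality shows that $|z_1|^{2\alpha\sigma}$ is locally integrable for every $\sigma\in(0,1)$. So $\alpha\ge-1$.

(b) The hypothesis persists, with a smaller $\varepsilon$, when $u,v$ are multiplied by $p>1$ close to $1$. It therefore suffices to show that each $|f_i|^{2c}e^{-u}$ is locally integrable. Take an integer $l\ge c$ and put $\tilde u=u+(l-c)\log|f_i|^2$. Then

$$\nu_E(\tilde u)\le l\operatorname{ord}_Ef_i+(1-\varepsilon)A_E.$$

By (a), $\operatorname{ord}_Ef_i\le CA_E$. So the valuative criterion applies to $f_i^l$ and $\tilde u$. ∎

Part (a) and the valuative criterion give

$$\lambda(u,x)=\sup_{\pi(E)=\{x\}}\frac{\nu_E(u)}{A_E},\qquad \nu_E(\varphi_0)\le\lambda_0A_E\ \text{ for all }E. \tag{2.1}$$

### 2.2 Smooth flows

The letter $\Phi$ always denotes a smooth solution of (1.1) on all of $X$. When discussing $\Phi$ we write $\omega_t=\theta_t+dd^c\Phi_t$, and

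$$\operatorname{tr}=\operatorname{tr}_{\omega_t},\qquad \Delta=\operatorname{tr}dd^c,\qquad \Box=\partial_t-\Delta,\qquad S=\operatorname{tr}\omega.$$

Differentiating (1.1) gives $\ddot\Phi=\operatorname{tr}\dot\omega_t$ and

$$\Box\Phi=\dot\Phi-n+\operatorname{tr}\theta_t,\qquad\Box\dot\Phi=\operatorname{tr}\chi,\qquad\Box\ddot\Phi=-|\dot\omega_t|^2\le-\ddot\Phi^2/n. \tag{2.2}$$

The maximum principle gives $\Phi\le\sup\Phi_0+C$ on $[0,T]$, and $\ddot\Phi\le n/t$. Thus $\Phi_t-nt\log t$ is concave in $t$, a fact also used in [DGL1]. In particular,

$$\dot\Phi_t\le(\Phi_t-\Phi_0)/t+n. \tag{2.3}$$

We also use the standard parabolic Schwarz inequality

$$\Box\log S\le C_0S. \tag{2.4}$$

Here $C_0>0$ depends only on an upper bound for the bisectional curvature of $\omega$ and a lower bound for $\eta$ with respect to $\omega$.

## 3. Proof of Theorem A

The first lemma is a variant of the $C^0$ estimate of [DL].

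**Lemma 3.1.** *Let $0<t\le T$, $p>1$ and $\kappa>0$. Let $v$ have analytic singularities, with $\theta_t+dd^cv\ge\kappa\omega$. Then $\Phi_t\ge v-C$, where $C$ depends on $\Phi$ only through an upper bound for $\|e^{(v-\Phi_0)/t}\|_{L^p}$.*

*Proof.* The function $e^{(v-\Phi_0)/t}$ is continuous. Choose a smooth $g$ with $1\le g-e^{(v-\Phi_0)/t}\le2$. By [Y], solve

$$(\kappa\omega+dd^c\rho)^n=cg\mu,\qquad\sup\rho=0.$$

The normalizing constant $c$ is bounded above and away from zero, and $|\rho|\le C$ by [Ko].

At a maximum point of $v+\rho-\Phi_t$, the function $v$ is smooth and $\omega_t\ge\kappa\omega+dd^c\rho$. By (2.3), at that point

$$c\,e^{(v-\Phi_0)/t}\le e^{\dot\Phi_t}\le e^{n+(\Phi_t-\Phi_0)/t}.$$

So $v-\Phi_t\le C$ there. Since $\rho$ is bounded, such a bound holds everywhere. ∎

**Proposition 3.2.** *Let $0\le s<t<T$. Then $\varphi_t\in\mathcal A_t$. For every $u\in\mathcal A_s$ there is $v$ with analytic singularities such that $u\le v+C$ and $v\le\varphi_t+C$.*

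*Proof.* By Jensen's inequality,

$$\int_Xe^{(\varphi^j_t-\varphi^j_0)/t}\mu\le\frac1t\int_0^t\!\!\int_Xe^{\dot\varphi^j_r}\mu\,dr\le V. \tag{3.1}$$

Fatou's lemma and Lemma 2.1(a) give $\varphi_t\in\mathcal A_t$.

Write $t=(1-\delta)s+\delta T$, and put $v=(1-\delta)u_m$, where $u_m$ is Demailly's approximation of $u$. Then $u\le v+C$ and

$$\theta_t+dd^cv\ge\delta\theta_T-\varepsilon_m\omega.$$

Lemma 2.1(a) gives $\nu_E(u_m)\ge\nu_E(u)-A_E/m$. With (2.1), this yields

$$\nu_E(\varphi_0)-\nu_E(v)\le\Big(\delta\lambda_0+(1-\delta)s+\frac1m\Big)A_E=\Big(t-\delta(T-\lambda_0)+\frac1m\Big)A_E.$$

For $m$ large, Lemma 2.1(b) gives $e^{(v-\varphi_0)/t}\in L^p$ for some $p>1$. Since $\varphi^j_0\ge\varphi_0$, Lemma 3.1 applies uniformly in $j$. ∎

By (2.1), $0\in\mathcal A_{\lambda_0}$. Hence $\tau\le\lambda_0$, and $\varphi_t$ is bounded for $t>\lambda_0$. So for any $T'\in(\lambda_0,T)$, the flows $\Phi=\varphi^j$ satisfy

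$$\Phi_0\le M,\qquad\Phi_{T'}\ge-M, \tag{3.2}$$

with $M$ independent of $j$.

**Lemma 3.3.** *Assume (3.2), let $0<a<b<T'$, and put $N=1+|\dot\Phi|$. On $[a,b]\times X$,*

$$\dot\Phi\ge-C,\qquad|\Phi|\le CN,\qquad e^{-CN}\omega\le\omega_t\le e^{CN}\omega. \tag{3.3}$$

*Moreover, there are smooth functions $F,G$ on $[a,b]\times X$ with*

$$\max(1,N/C)\le F\le G\le CN,\qquad\Box F\ge0\ge\Box G,\qquad\partial_tF\le C. \tag{3.4}$$

*The constant $C$ depends on $\Phi$ only through $M$.*

*Proof.* Work on $[a/2,b]$. Taylor's formula and $\ddot\Phi\le n/t$ give

$$\Phi_t+(T'-t)\dot\Phi_t\ge\Phi_{T'}-C\ge-C. \tag{3.5}$$

Since $\Phi\le C$, the first two bounds in (3.3) follow.

Set $F=(T-t)\dot\Phi+\Phi+nt+C_1$, as in [TZ]. By (3.5), $F\ge(T-T')\dot\Phi-C+C_1$. For $C_1$ large, $F\ge1$ and $F$ is comparable to $N$. By (2.2),

$$\Box F=\operatorname{tr}\theta_T\ge cS,\qquad\partial_tF=(T-t)\ddot\Phi+n\le C.$$

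Choose constants with $C_2\theta_t\ge\theta_T$, $C_3\ge n-\dot\Phi$ and $C_4\ge\Phi+C_3t$. Then

$$G=F+C_2(C_4-\Phi-C_3t)$$

satisfies $F\le G\le CN$ and $\Box G\le0$.

Finally, let $H=\log\big((t-a/2)S\big)-C_5F$. For $C_5$ large, (2.4) gives $\Box H\le(t-a/2)^{-1}-S$. At a maximum of $H$ we have $(t-a/2)S\le1$, so $H\le0$ everywhere. Thus $S\le e^{CN}$ on $[a,b]$. Together with $\omega_t^n\le e^N\mu$, this gives the last bound in (3.3). ∎

*Proof of Theorem A.* (1) We know that $\varphi_t\in\mathcal A_t$. If $u\in\mathcal A_t$, then $(1-\delta)u+\delta\varphi_0\in\mathcal A_{(1-\delta)t}$. Proposition 3.2 gives

$$\nu_E(\varphi_t)\le(1-\delta)\nu_E(u)+\delta\nu_E(\varphi_0).$$

Let $\delta\to0$.

(2) If $t<\tau(x)$, then $\nu(\varphi_t,x)>0$ because $\varphi_t\in\mathcal A_t$.

Suppose $\tau(x)<s<t$. There are $s'<s$ and $u\in\mathcal A_{s'}$ with $\nu(u,x)=0$. Proposition 3.2 gives $v\le\varphi_s+C$ with analytic singularities and $\nu(v,x)=0$. So $v$ and $\varphi_s$ are bounded near $x$. In particular $\tau\le s$ near $x$, so $\mathcal R$ is open.

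Concavity in time now bounds $\dot\varphi^j$ from above near $(t,x)$, uniformly in $j$. By (3.3), the potentials are uniformly bounded there and the metrics are uniformly equivalent to $\omega$. The parabolic Evans–Krylov and Schauder estimates [BEG, Theorem 4.1.4] give smooth convergence.

(3) For $s<t$, apply Proposition 3.2 to $u=\varphi_s$ and the time $(s+t)/2$, and call the resulting function $v_s$. By (2),

$$Z_t\subset\{v_s=-\infty\}\subset Z_s.$$

Since $Z_t=\bigcap_{s<t}Z_s$, the set $Z_t$ is an intersection of proper analytic sets. The last assertion holds because decreasing sequences of analytic subsets of $X$ are stationary. ∎

**Example.** We transfer Qin's mechanism to the untwisted flow. Let $X$ be an elliptic K3 surface with irreducible fibres, a section $\Sigma$ and a smooth fibre $\Gamma$. Take $\eta=0$ and the initial current $2\pi([\Sigma]+3[\Gamma])$, whose class is Kähler.

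Let $u\in\mathcal A_t$. Remove the parts of its current along $\Sigma$ and $\Gamma$, and intersect the rest with $\Sigma$. This gives $1+2\nu_\Sigma(u)-\nu_\Gamma(u)\ge0$, so $\nu_\Sigma(u)\ge1-t/2$. On the other hand, $\Sigma+2\Gamma$ is semiample, so $2\pi[\Gamma]$ plus a smooth semipositive form gives an element of $\mathcal A_2$.

Hence $\tau=2$ on $\Sigma\setminus\Gamma$, where $\lambda(\varphi_0,\cdot)=1$. So $Z_t$ cannot be replaced by $\{\lambda(\varphi_0,\cdot)\ge t\}$ in Theorem B.

## 4. A Harnack inequality

We write $\langle\nabla f,\nabla h\rangle=\operatorname{Re}(g^{i\bar j}f_ih_{\bar j})$, where $g$ is the metric of $\omega_t$.

**Theorem 4.1.** *Let $\omega_t$, $a\le t\le b$, be a smooth solution of $\dot\omega_t=-\operatorname{Ric}(\omega_t)+\eta$ on $X$, and put $q=\operatorname{tr}\dot\omega_t$. Assume $\eta\ge-K\omega_t$ and $q\le K$. Let $F,G$ be smooth functions with*

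$$1\le F\le G\le KF,\qquad\Box F\ge0\ge\Box G,\qquad\partial_tF\le K.$$

*Let $w$ solve $\Box w=0$ with $w_a=\log F_a$. Then, for $(a+b)/2\le t\le b$,*

$$|\nabla w|\le C,\qquad 0\le w\le\log F\le w+C.$$

*The constant $C$ depends only on $n$, $K$ and upper and positive lower bounds for $b-a$.*

Step 1 below is Perelman's $\mathcal F$-monotonicity [P, §1], applied to heat kernel measures as in [Ba]. The Poincaré inequality in Step 3 is that of Hein–Naber [HN]. We prove both because of the twist.

*Proof.* We have $\partial_t\omega_t^n=q\,\omega_t^n$ and $\Box q=-|\dot\omega|^2$. For any smooth $h$, Bochner's formula gives

$$\Box|\nabla h|^2=-|\nabla\nabla h|^2-|dd^ch|^2-\eta(\nabla h,\nabla h)+2\langle\nabla h,\nabla\Box h\rangle, \tag{4.1}$$

where $\nabla\nabla h$ is the $(2,0)$ part of the Hessian.

Fix $(t,x)$. For $a\le s<t$, let $dp_s=e^k\omega_s^n$ be the conjugate heat kernel measure based at $(t,x)$. It is a smooth positive probability measure, and it tends to $\delta_x$ as $s\uparrow t$. It satisfies $\partial_sk=-\Delta k-|\nabla k|^2-q$ and

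$$\frac d{ds}\int h\,dp_s=\int\Box h\,dp_s,\qquad\int\Delta h\,dp_s=-\int\langle\nabla h,\nabla k\rangle\,dp_s. \tag{4.2}$$

**Step 1. We show that $I(s):=\int|\nabla k|^2dp_s\le C/(t-s)$.**

All integrals in this step are against $dp_s$. Put

$$\mathcal F=\int(|\nabla k|^2-q)=-\int\operatorname{tr}(dd^ck+\dot\omega).$$

We have $\Box k=-2\Delta k-|\nabla k|^2-q$. Using (4.2) with $h=|\nabla k|^2$ and the elliptic Bochner formula, we get

$$\int\langle\nabla k,\nabla\Box k\rangle=\int\Big(|\nabla\nabla k|^2+|dd^ck|^2+\operatorname{Ric}(\nabla k,\nabla k)-\langle\nabla k,\nabla q\rangle\Big).$$

Since $\dot\omega$ is closed, its divergence is $\nabla q$. Hence

$$-\int\langle\nabla k,\nabla q\rangle=\int\Big(\langle\dot\omega,dd^ck\rangle+\dot\omega(\nabla k,\nabla k)\Big).$$

Combine these identities with (4.1) and $\operatorname{Ric}+\dot\omega=\eta$:

$$\mathcal F'=\int\Big(|\nabla\nabla k|^2+|dd^ck+\dot\omega|^2+\eta(\nabla k,\nabla k)\Big)\ge\frac{\mathcal F^2}n-KI.$$

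Since $I\le\mathcal F+K$, we have $\mathcal F'\ge\mathcal F^2/(2n)$ whenever $\mathcal F\ge C(n,K)$. As $\mathcal F$ does not blow up before time $t$,

$$\mathcal F(s)\le\max\{C(n,K),\,2n/(t-s)\}.$$

This proves the claim.

**Step 2. An energy bound for $f=\log F$.**

We have $\Box f\ge|\nabla f|^2$ and $\partial_sf\le K$. In particular $0\le w\le f$. Put

$$J(s)=\int\Box f\,dp_s\ge\int|\nabla f|^2dp_s.$$

By (4.2), $J\le K+\sqrt{JI}$, so $J\le2K+I$. Thus there is a controlled constant $\gamma>0$ with

$$\int|\nabla f_s|^2dp_s\le J(s)\le\frac\gamma{t-s}. \tag{4.3}$$

Integrating $J$ from $a$ to $s$ gives

$$\bar f_s:=\int f_s\,dp_s\le w(t,x)+\gamma\log\frac{t-a}{t-s}. \tag{4.4}$$

**Step 3. Gradient and variance bounds.**

Let $h$ solve $\Box h=0$ on $[s,t]$ with $h_s=f_s$. By (4.1), $\Box|\nabla h|^2\le K|\nabla h|^2$. So (4.3) gives

$$\int|\nabla h_r|^2dp_r\le\frac C{t-s}\qquad(s\le r\le t).$$

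Taking $s=a$ and $r=t$ yields

$$|\nabla w|^2(t,x)\le C/(t-a). \tag{4.5}$$

Since $\Box h^2=-2|\nabla h|^2$ and $h(t,x)=\bar f_s$, we also obtain

$$\int(f_s-\bar f_s)^2dp_s=2\int_s^t\!\!\int|\nabla h_r|^2dp_r\,dr\le C. \tag{4.6}$$

**Step 4. The upper bound for $F$.**

Put $a'=a+(b-a)/4$ and $Q(t)=\max_XG_te^{-w_t}$. Let $a'\le s<t$. By (4.5), on $[a',b]$ we have $\Box e^{2w}=-4|\nabla w|^2e^{2w}\ge-Ce^{2w}$. Therefore

$$\int e^{2w_s}dp_s\le Ce^{2w(t,x)}.$$

For $L>0$ let $W=\{f_s>\bar f_s+L\}$. By (4.6), $p_s(W)\le C/L^2$. Using $\Box G\le0$, Cauchy–Schwarz and (4.4),

$$\begin{aligned}G(t,x)\le\int G_s\,dp_s&\le Ke^{\bar f_s+L}+Q(s)\int_We^{w_s}dp_s\\&\le\Big(\frac{Ce^L}{(t-s)^\gamma}+\frac CL\,Q(s)\Big)e^{w(t,x)}.\end{aligned}$$

Fix $L$ so that $C/L\le2^{-\gamma-1}$. Since $x$ is arbitrary,

$$Q(t)\le2^{-\gamma-1}Q(s)+C(t-s)^{-\gamma}\qquad(a'\le s<t\le b).$$

Iterate along the times $t_i=a'+2^{-i}(t-a')$. The function $Q$ is continuous on $[a,b]$, so the remainder term tends to zero. The resulting geometric series gives $Q(t)\le C(t-a')^{-\gamma}$. Hence $F\le G\le Ce^w$ for $t\ge(a+b)/2$. ∎

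## 5. Completeness

Part (b) of the next proposition carries a bound at a single point backward in time. This is what allows us to include the jumping times.

**Proposition 5.1.** *In the setting of Lemma 3.3, assume $\eta\ge-K\omega_t$ on $[a,b]\times X$.*

*(a) For all $x,y$, we have $\log N(b,x)\le\log N(b,y)+Cd_{\omega_b}(x,y)+C$.*

*(b) If $N(b,x)\le L$, then $N\le CL$ on $[b-\varepsilon,b]\times B_\omega(x,e^{-CL})$, for some $\varepsilon=\varepsilon(L)>0$.*

*The constants depend on $\Phi$ only through $M$ and $K$. They are uniform when $a$, $b-a$ and $T'-b$ stay away from zero.*

*Proof.* Apply Theorem 4.1 to the functions in (3.4), noting that $q=\ddot\Phi\le n/a$. Part (a) follows at once.

For (b), consider only times $t\ge(a+b)/2$. We have $w(b,x)\le m:=\log(CL)$. On the set $\{w\le m+4\}$, Theorem 4.1 and (3.3) give

$$N\le CL,\qquad\Lambda^{-1}\omega\le\omega_t\le\Lambda\omega,\qquad|\nabla w|_\omega\le\Lambda,\qquad\text{where }\Lambda=e^{CL}.$$

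Take coordinates $z$ centred at $x$, by translation from a fixed finite atlas. Let $B=\{|z|\le r\}$ with $r=c/\Lambda$ and $c$ small. Integrating the gradient bound along rays shows that

$$w(t,x)\le m+3\quad\Longrightarrow\quad|w(t,\cdot)-w(t,x)|\le1\ \text{ on }B. \tag{5.1}$$

Suppose $w(t',x)=m+3$ for some $t'$, and take the last such time. By (5.1), $w\le m+4$ on $[t',b]\times B$, so $\Delta|z|^2\le C\Lambda$ there. Thus

$$\underline w=(m+2)\Big(1-\frac{|z|^2+C\Lambda(t-t')}{r^2}\Big)$$

satisfies $\Box\underline w\le0$. At $t=t'$ we have $\underline w\le m+2\le w$. On $\partial B$ we have $\underline w\le0\le w$. Hence $\underline w(b,x)\le w(b,x)\le m$, which means

$$b-t'\ge\frac{2r^2}{C\Lambda(m+2)}.$$

Let $\varepsilon$ be the smaller of this bound and $(b-a)/2$. Whether or not $t'$ exists, $w(t,x)\le m+3$ on $[b-\varepsilon,b]$. Now (5.1) proves (b). ∎

*Proof of Theorem B.* Write $\omega_r^j=\theta_r+dd^c\varphi^j_r$.

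**Step 1. There are $0<a<t$ and $K$ with $\eta\ge-K\omega^j_r$ for all $j$ and all $r\in[a,t]$.**

In case (ii), choose the approximants with $\omega^j_0\ge\varepsilon\omega$. By (2.4), $S\le(\varepsilon/n-C_0r)^{-1}$ at time $r$. So $c_0=1/(nC_0)$ works.

In case (i), choose $0<s<t$ with $Z_s=Z_t$. By Theorem A, $S$ is uniformly bounded for $r\in[s,t]$ outside any neighbourhood of $Z_t$. Near the positive-dimensional components we have $\eta\ge0$.

It remains to treat an isolated point of $Z_t$. Take a coordinate ball $B$ around it whose boundary misses $Z_t$. By (2.4), for $C$ large,

$$\Box\big(\log((r-s)S)+C|z|^2\big)\le\frac1{r-s}-S.$$

The maximum principle bounds $(r-s)S$ on $[s,t]\times B$, uniformly in $j$. Take $a=(s+t)/2$.

This argument also shows that $\omega_t$ is a Kähler current whenever $Z_t$ is finite.

**Step 2. Completeness.**

Assume $Z_t\ne\emptyset$. Apply Proposition 5.1 to $\varphi^j$ with $b=t$. Let $x\notin Z_t$ and put $L=2+|\dot\varphi_t(x)|$. For large $j$, part (b) and (3.3) bound $\varphi^j_{t-\varepsilon}$ uniformly on $B_\omega(x,e^{-CL})$. By Theorem A, $\tau\le t-\varepsilon$ on this ball. Hence the ball misses $Z_t$, and

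$$2+|\dot\varphi_t(x)|\ge C^{-1}\log\frac1{\operatorname{dist}_\omega(x,Z_t)}.$$

The lengths of any fixed compact path in $X\setminus Z_t$ converge as $j\to\infty$. So part (a) passes to the limit and gives (1.2). Closed bounded subsets of $(X\setminus Z_t,\omega_t)$ are therefore compact.

**Step 3. The poles of $\varphi_t$.**

Suppose $x\in Z_t$ and $\varphi_t(x)>-\infty$. Take a holomorphic disc centred at $x$ that meets $Z_t$ only at $x$. On the punctured disc write $\omega_t=h^2\,i\,d\zeta\wedge d\bar\zeta$.

The Poisson–Jensen formula shows that $h^2\log(1/|\zeta|)$ is integrable near $0$. So along some ray, $\int_0^{1/2}h^2r\log(1/r)\,dr<\infty$. By Cauchy–Schwarz,

$$\int_\rho^{1/2}h\,dr=O\Big(\sqrt{\log\log(1/\rho)}\Big)\qquad(\rho\to0).$$

This contradicts (1.2). ∎

*Proof of Corollary C.* Since $\varphi_0\in\mathcal A_0$, the analytic set $Z_t$ lies in $\{\nu(\varphi_0,\cdot)>0\}$. So it is finite. Theorem B and Step 1 of its proof show that $\omega_t$ is a Kähler current, complete on $X\setminus Z_t$.

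Put $\ell=\lambda(\varphi_0,x)$. From $\varphi_t\in\mathcal A_t$ and (2.1) we get $\lambda(\varphi_t,x)\ge\ell-t$. Hence $\tau(x)\ge\ell$.

Let $\ell<s<T$. Choose a ball $B$ around $x$ such that $\partial B\cap Z_s=\emptyset$ and $e^{-\varphi_0/s}$ is integrable near $\bar B$. Define $u=\max(\varphi_s,-L)$ on $B$ and $u=\varphi_s$ elsewhere. For $L$ large, $u$ is $\theta_s$-psh.

If $\pi(E)$ meets $\bar B$, then $\nu_E(\varphi_0)-sA_E\le0$. Otherwise $\nu_E(u)=\nu_E(\varphi_s)$. Thus $u\in\mathcal A_s$, and $\tau(x)\le s$.

For $t\le s$ we have $(1-t/s)\varphi_0+(t/s)u\in\mathcal A_t$. Theorem A(1) and (2.1) give $\lambda(\varphi_t,x)\le(1-t/s)\ell$. Letting $s\downarrow\ell$ proves both formulas. ∎

## 6. Uniqueness and stability

A *generalized weak flow* is defined like a weak flow, except that the open sets $\Omega_t$ need only have full measure. Completeness then refers to each connected component.

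Write $\mathcal M_{s,t}u$ for the value at time $t$ of the maximal flow started from $u$ at time $s$. Independence of the approximation gives $\mathcal M_{s,t}\mathcal M_{r,s}=\mathcal M_{r,t}$.

Let $\psi$ be a generalized weak flow, and choose $T$ so that $\Omega_T=X$. The non-pluripolar mass bound [GZ1] gives $\int_{\Omega_t}e^{\dot\psi_t}\mu\le V$. As in (3.1),

$$\int_Xe^{(\psi_T-\psi_s)/(T-s)}\mu\le V\qquad(0\le s<T).$$

Hence $\lambda(\psi_s)\le T-s<T_{\max}-s$. So $\mathcal M_{s,t}\psi_s$ is defined, and Theorem A applies to it.

**Lemma 6.1.** *Let $\psi$ be a complete generalized weak flow, and let $0<s<b<T$ and $K\geq 0$. For $t\in[s,b]$, assume that $\ddot\psi_t\le K$ on $\Omega_t$ and that $\psi_t\le\Psi_t:=\mathcal M_{s,t}\psi_s$. Then $\psi_t=\Psi_t$ on $[s,b]$.*

*Proof.* The function $\Psi$ is locally bounded on $\mathcal U\cap\{s<t<b\}$, so it is smooth there by Theorem A. Put $h=\Psi-\psi\ge0$. Since $\Psi$ is a decreasing limit of smooth flows, $h_t\to0$ pointwise on $\Omega_s$ as $t\downarrow s$.

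The measures $m_t=e^{-K(t-s)}e^{\dot\psi_t}\mu$ decrease in $t$. For $s<r\le t<b$, therefore,

$$\int e^{\dot h_r}\,dm_t\le\int e^{\dot\Psi_r}\mu\le V.$$

Jensen's inequality and Fatou's lemma give $\int e^{h_t/(t-s)}dm_t\le V$. Consequently

$$\int h_t^2\,dm_t\le2V(t-s)^2,\qquad\int(\dot h_t)_+^2\,dm_t\le2V. \tag{6.1}$$

Concavity of $\log\det$ gives $\dot h\le\Delta h$, where $\Delta$ is the Laplacian of $\theta_t+dd^c\psi_t$. By completeness, there are compactly supported Lipschitz functions $0\le\zeta_i\uparrow1$ on $\Omega_t$ with $|\nabla\zeta_i|\le1/i$. Integration by parts gives

$$\int\zeta_i^2h\dot h\,dm_t\le\int\zeta_i^2h\Delta h\,dm_t\le\int h^2|\nabla\zeta_i|^2dm_t\longrightarrow0.$$

By (6.1), the positive part of $h\dot h$ has uniformly bounded integral. Hence $\int h\dot h\,dm_t\le0$.

Now integrate the pointwise inequality $\partial_t(h^2m_t)\le2h\dot h\,m_t$ over $[r,t]\times\Omega_s$:

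$$\int h_t^2\,dm_t\le\int h_r^2\,dm_r\le2V(r-s)^2.$$

Letting $r\downarrow s$ gives $h_t=0$ almost everywhere, so $\psi_t=\Psi_t$. The case $t=b$ follows by $L^1$-continuity. ∎

The next lemma adapts the time-shift argument of [DL, §5].

**Lemma 6.2.** *Let $\psi$ be a generalized weak flow and $s_0\ge0$. If $\psi_t=\mathcal M_{s,t}\psi_s$ whenever $s_0<s\le t$, then the same holds for $s=s_0$.*

*Proof.* After a shift of time we may take $s_0=0$. Let $\Phi^j$ be smooth flows decreasing to $\Psi_t=\mathcal M_{0,t}\psi_0$. By comparison,

$$\psi_t\le\Phi^j_t+\sup_X(\psi_s-\Phi^j_s).$$

Let $s\to0$, using Hartogs' lemma, and then let $j\to\infty$. This gives $\psi\le\Psi$.

For a smooth flow on $[s,T]$, concavity of $\Phi_t-n(t-s)\log(t-s)$ gives

$$\Phi_{(1-\delta)s+\delta T}\ge(1-\delta)\Phi_s+\delta\Phi_T+n(T-s)\delta\log\delta. \tag{6.2}$$

This passes to $\psi$ for $s>0$, and then to $s=0$ by continuity. Since $\psi_T$ is bounded,

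$$\psi_{\delta T}\ge(1-\delta)\psi_0-\epsilon(\delta),\qquad\text{where }\epsilon(\delta)\to0\text{ as }\delta\to0.$$

Write $t=(1-\delta)\sigma+\delta T$ with $0\le\sigma\le T$. Since $\theta_t\ge(1-\delta)\theta_\sigma$, the function

$$(1-\delta)\Phi^j_\sigma+n(t-\delta T)\log(1-\delta)$$

is a smooth subsolution of (1.1) for $t\in[\delta T,T]$. Compare it with the smooth flow having the same initial value, and let $j\to\infty$:

$$(1-\delta)\Psi_\sigma+nT\log(1-\delta)\le\mathcal M_{\delta T,t}\big((1-\delta)\psi_0\big)\le\psi_t+\epsilon(\delta).$$

Letting $\delta\to0$ with $\sigma$ fixed gives $\Psi_\sigma\le\psi_\sigma$. ∎

### Proof of Theorem D(1)

By Theorem A, the maximal flow is continuous in $t>0$ at almost every point of $X$. Compactness of quasi-psh functions makes it $L^1$-continuous. So it is a weak flow, and it is complete by Theorem B.

Let $\psi$ be any complete weak flow from $\varphi_0$.

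**Step 1. We have $\psi_t\le\mathcal M_{s,t}\psi_s$ for $s>0$** (compare [DL, §5.2]).

By [DP, Lemma 2.1], there is $\rho\le0$ with analytic singularities exactly along $X\setminus\Omega_s$. After scaling, $\theta_t+dd^c\rho\ge c\omega$ on $[s,T]$. By concavity of $\log\det$,

$$(1-\delta)\psi_t+\delta\rho-C\delta t$$

is a subsolution on $[s,T]\times\Omega_s$. It tends to $-\infty$ at $\partial\Omega_s$, uniformly in $t$. So it is at most $\Phi_t+O(\delta)$ for any smooth flow with $\Phi_s\ge\psi_s$. Let $\delta\to0$, and then let $\Phi_s\downarrow\psi_s$.

**Step 2. If $\Omega_t$ is constant on $[s,b]$, then $q=\ddot\psi\le n/(t-s)$ there.**

This is Chen's argument [Ch]. Fix $y\in\Omega_s$. Perelman's estimate [P, Lemma 8.3(a)] gives $\Box d_t(y,\cdot)\ge-C$ in the barrier sense where $d_t\ge1$. Its proof uses only completeness, a Ricci bound near $y$, and the inequality $\dot\omega_t\ge-\operatorname{Ric}(\omega_t)$. So it applies when $\eta\ge0$.

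Let $\xi$ be a decreasing cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $\xi'^2\le C\xi$. For $R\ge1$, the function $\zeta=\xi(d_t(y,\cdot)/R)$ has compact support and satisfies

$$\Box\zeta+2|\nabla\zeta|^2/\zeta\le C/R.$$

At a positive maximum of $(t-s)\zeta q$, Calabi's trick and (2.2) give

$$0\le\zeta q+(t-s)\big(-\zeta q^2/n+Cq/R\big).$$

Thus $(t-s)\zeta q\le n+C'/R$. Let $R\to\infty$.

**Step 3. Backward induction.**

Let $\mathcal I$ be the set of $s_*\ge0$ such that $\psi_t=\mathcal M_{s,t}\psi_s$ whenever $s_*\le s\le t$. It contains every $s_*$ with $\Omega_{s_*}=X$. By Lemma 6.2, $s_0=\inf\mathcal I$ belongs to $\mathcal I$.

Suppose $s_0>0$. Since $\mathcal U$ is open, $\Omega_{s_0}=\bigcup_{s<s_0}\Omega_s$. These sets are Zariski open, so $\Omega_s$ is constant on some interval $[s_0-2\varepsilon,s_0]$. By Step 2, $\ddot\psi\le n/\varepsilon$ on $[s_0-\varepsilon,s_0]$.

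Step 1, Lemma 6.1 and the semigroup property now give $s_0-\varepsilon\in\mathcal I$. This is a contradiction. So $s_0=0$ and $\psi=\varphi$. ∎

### Proof of Theorem D(2)

First assume that each $u_k$ is smooth and strictly $\omega$-psh. Let $\Phi^k$ be its flow and put $N^k=1+|\dot\Phi^k|$.

Semicontinuity and Lemma 3.1 with $v=0$ give (3.2) uniformly in $k$, for each $T'\in(\lambda_0,T)$. Proposition 5.1(b), together with $\ddot\Phi^k\le n/t$ and $\dot\Phi^k\ge-C$, gives the following property.

> **(P)** If $t$ lies in a fixed compact subset of $(0,T_{\max})$ and $N^k(t,x)\le L$, then $N^k\le L'$ on the space-time ball of radius $r$ about $(t,x)$. Here $L'$ and $r>0$ are independent of $k,t,x$.

**Construction of a limit.** Fix a countable basis of relatively compact open sets $B\subset(0,T_{\max})\times X$. After passing to a subsequence, each sequence $\sup_BN^k$ is either bounded or tends to infinity. Let $\mathcal U$ be the union of the sets $B$ of the first kind. By (P), $N^k\to\infty$ at every point outside $\mathcal U$.

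By (3.3) and interior estimates, a further subsequence converges smoothly on $\mathcal U$ to a solution $\psi$ with $\ddot\psi\le n/t$. The slices $\Omega_t$ have the required properties:

- They increase, because $\ddot\Phi^k\le n/t$.
- They have full measure, by Fatou's lemma and $\int e^{\dot\Phi^k_t}\mu\le V$.
- They equal $X$ for $t>\lambda_0$, by (3.2) and concavity in time.

By compactness of quasi-psh functions, $\Phi^k_t$ converges in $L^1$ to a $\theta_t$-psh extension of $\psi_t$, and this extension is $L^1$-continuous for $t>0$.

Put $\psi_0=\varphi_0$. Comparison and Hartogs' lemma give $\psi_t\le\mathcal M_{s,t}\psi_s$ for all $0\le s\le t$. The case $s=0$, together with the limit of (6.2), gives continuity at $t=0$. So $\psi$ is a generalized weak flow.

**Identification of the limit.** By Proposition 5.1(a), $|\dot\psi_t|$ is bounded on every metrically bounded subset of a component of $\Omega_t$. By (P), such a subset stays at positive $\omega$-distance from $X\setminus\Omega_t$. Thus $\psi$ is complete, and Lemmas 6.1 and 6.2 give $\psi=\varphi$.

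By Theorem A, $\Omega_t$ is an open subset of the connected manifold $X\setminus Z_t$. It is complete for $\omega_t$, so it is also closed there. Hence $\mathcal U=\mathcal R$. The argument applies to every subsequence, so the whole sequence converges.

**General data.** By semicontinuity, $\lambda(u_k)<T_{\max}$ for large $k$. Choose smooth strictly $\omega$-psh functions $u_{k,j}\downarrow u_k$ with $\|u_{k,j}-u_k\|_{L^1}\le1/k$ for all $j$.

The smooth case applies to $u_{k,j_k}$ for every choice of indices $j_k$. So the flows from $u_{k,j}$ converge to $\varphi$ as $k\to\infty$, uniformly in $j$. This holds in $L^1$ at each time, and in every $C^l$ norm on compact subsets of $\mathcal R$. Let $j\to\infty$. By Theorem A, the maximal flow from $u_k$ is smooth near any given compact subset of $\mathcal R$ for large $k$, and it converges as claimed. ∎
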